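\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\zer}{zer}
\newcommand{\Err}{\mathcal{E}}

\title{Almost injective functions on sets of real numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each $k\ge2$ we construct a rational function $f$ of $k$ variables such that, for every finite set $A$ of reals, $f$ is injective on $A^k$ once $O(|A|^{3/2})$ points are removed. In particular $f$ takes $|A|^k-O(|A|^{3/2})$ values on $A^k$.

We also construct a polynomial with integer coefficients for which it is enough to remove $O(|A|^{2-c})$ points, where $c=c(k)>0$. So there is a polynomial in two variables taking $(1-o(1))|A|^2$ values on every $A\times A$. The best exponent in the literature for such polynomials was $3/2$.

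The proofs use the product formula in number fields and auxiliary polynomials. No geometric incidence theorem is needed.
\end{abstract}

\setlength{\parindent}{0em}
\setlength{\parskip}{1.5ex plus 0.5ex minus 0.5ex}

\section{Introduction}

We write $X=O(Y)$, $X\ll Y$ or $Y\gg X$ when $|X|\le CY$ for a constant $C$, which never depends on the set $A$.

\subsection{Expanders and collisions}

For a function $f$ of $k$ variables and a finite set $A\subseteq\mathbb R$, let $f(A)$ be the image of $A^k$. The aim in the study of expanders is to find polynomials or rational functions, in as few variables as possible, for which $f(A)$ is always large.

Jones \cite{J} used cross ratios to obtain $|f(A)|\gg|A|^2/\log|A|$ with three variables and $|f(A)|\gg|A|^2$ with four, and asked how far these bounds could be raised. Rudnev \cite{R} improved the four-variable exponent to $2+2/11-o(1)$, and other superquadratic examples appear in \cite{BRZ}. Garaev and Konyagin \cite{GK} recently gave a polynomial in $k+2$ variables with $|f(A)|\gg|A|^k$ for complex sets, and asked whether fewer variables would do.

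For two variables, Elekes and R\'onyai \cite{ER} showed that every polynomial expands unless it has a special additive or multiplicative form. The exponent $4/3$ is due to Raz, Sharir and Solymosi \cite{RSS}, and $3/2$ to Solymosi and Zahl \cite{SZ}. Elekes conjectured that the exponent $2-o(1)$ always holds. Following the disproof of the real sum-product conjecture \cite{BSSZ}, Pohoata \cite{P} showed that this is false. This leaves the problem of how well the \emph{best} function can do.

The ideal would be a function with no collisions $f(x)=f(y)$ at distinct points. Poonen \cite{Po} deduced from the Bombieri--Lang conjecture that some polynomial is injective on $\mathbb Q^2$. Over $\mathbb R$ this is impossible. Every rational function of $k\ge2$ real variables has an infinite level set, and the coordinates of points on it give arbitrarily large sets $A$ with
\begin{equation}\label{eq:lower}
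|A|^k-|f(A)|\gg|A|.
\end{equation}
We show that one can nevertheless come close to injectivity on every finite set, with an exceptional set that is subquadratic whatever the number of variables.

\subsection{Statement of results}

Fix $k\ge2$. For a point $x=(x_1,\dots,x_k)$ we adopt the convention that $x_0=2$. Given positive integers $L,M$ and polynomials $\theta_1,\dots,\theta_L\in\mathbb Z[x_1,\dots,x_k]$, which we call \textbf{labels}, set
\begin{align*}
g(x)&=\prod_{i=0}^k\prod_{l=1}^L\Big(\big(x_i^M-\theta_l(x)\big)^2+1\Big),\\
f(x)&=g(x)+\sum_{j=1}^k\frac{x_j}{g(x)^{24(k+1)+j}}.
\end{align*}
Since $g\ge1$ on $\mathbb R^k$, the function $f$ has no real poles. In Section \ref{section:parameters} we choose a large $L$, then sufficiently general labels, and then a large $M$, all depending only on $k$. With these choices we have the following.

\begin{theorem}\label{theorem:f}
For every finite $A\subseteq\mathbb R$, the function $f$ is injective on the complement in $A^k$ of a set of $O(|A|^{3/2})$ points. In particular
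$$|f(A)|=|A|^k-O\big(|A|^{3/2}\big).$$
\end{theorem}

\begin{theorem}\label{theorem:g}
There is $c=c(k)>0$ such that for every finite $A\subseteq\mathbb R$, the polynomial $g$ is injective on the complement in $A^k$ of a set of $O(|A|^{2-c})$ points. In particular
$$|g(A)|=|A|^k-O\big(|A|^{2-c}\big).$$
\end{theorem}

Injectivity also controls very sparse sets of inputs. Every $G\subseteq A^k$ satisfies $|f(G)|\ge|G|-O(|A|^{3/2})$. For example, each level hypersurface of $f$ contains $O(|A|^{3/2})$ points of $A^k$, against the trivial bound $O(|A|^{k-1})$. Taking $k=2$ and applying the theorems to $A\cup B$ shows that $f$ and $g$ each take $(1-o(1))n^2$ values on $A\times B$ whenever $|A|=|B|=n$.

We prove both injectivity statements for $A\subseteq\mathbb C$ as well, provided that the $O(|A|^{k-1})$ zeros of $g$ in $A^k$ are also removed. This answers the question of Garaev and Konyagin with the least possible number of variables.

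Our functions have very large degree, and we do not determine the growth exponent of the cross ratio itself. The constant $c$ is ineffective, and a gap remains between (\ref{eq:lower}) and Theorem \ref{theorem:f}.

\begin{question}
Is there a rational function of two variables that is injective on every finite $A\times A\subseteq\mathbb R^2$ after the removal of $O(|A|)$ points?
\end{question}

The idea behind $f$ is that it consists of an `integer part' $g(x)$ and a `fractional part' that records $x$ in base $g(x)$. Over a number field, these can be separated unless the zeros of the factors of $g(x)$ overlap substantially with the poles of an element of $A$. Such overlaps behave like the edges of a graph in which any two vertices have boundedly many common neighbours. This is the source of the exponent $3/2$.

Section \ref{section:background} sets up heights. Section \ref{section:lemmas} shows that large overlaps force algebraic relations, and that general labels avoid those relations. Section \ref{section:counting} turns this into counting statements, and Section \ref{section:proofs} deduces the theorems.

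\section{Background on heights and overlaps}\label{section:background}

The facts about heights used here can be found in \cite{BG}. The strategy of moving a real configuration to a number field and comparing all its absolute values has also been used for the pinned distance problem \cite{O}.

\subsection{Poles and zeros}

Let $K$ be a number field. For each place $v$, let $|\cdot|_v$ be the absolute value extending the usual real or $p$-adic one on $\mathbb Q$. For a finitely supported real function $\phi$ on the places, write
$$\int\phi=\sum_v\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}\,\phi(v).$$
The archimedean places have total weight $1$. To $z\in K$ we attach the functions
$$\pol(z)=\max(\log|z|_v,0),\qquad\zer(z)=\max(-\log|z|_v,0)$$
of $v$, the second only when $z\ne0$. We usually omit the subscript $v$. The \textbf{height} of $z$ is $h(z)=\int\pol(z)$. For $z\ne0$ the product formula says that $\int\log|z|=0$, so $\int\zer(z)=h(z)$.

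For $\eta\ge\log2$, the symbol $\Err(\eta)$ denotes a non-negative function with integral $O(\eta)$, which may change from line to line. Suppose that $z$ is obtained by evaluating one of a fixed finite list of polynomials over $\mathbb Z[\sqrt{-1}]$ at numbers of height at most $\eta$. The triangle inequality gives $\pol(z)=\Err(\eta)$, and so $\zer(z)=\Err(\eta)$ if $z\ne0$. It also gives, for every $X\in K$,
\begin{equation}\label{eq:shift}
|\pol(X-z)-\pol(X)|\le\Err(\eta).
\end{equation}
None of the implied constants depends on $K$.

\subsection{Overlaps}

The \textbf{overlap} of two non-negative functions is
$$\langle\phi,\psi\rangle=\int\min(\phi,\psi).$$
It is monotone and subadditive in each argument. For non-zero integers $a,b$ we have $\langle\zer(a),\zer(b)\rangle=\log\gcd(a,b)$, so this is a form of the generalised greatest common divisor \cite{S}.

\begin{definition}
Let $0<\delta,\epsilon\le1$ and $H\ge1/\epsilon$, and let $X,Y\in K$ have height at most $H$. A point $(\alpha,\beta)\in K^2$ is \textbf{close} to $(X,Y)$ if $\alpha\ne X$, $\beta\ne Y$ and
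$$h(\alpha),h(\beta)\le\epsilon H,\qquad\langle\zer(X-\alpha),\zer(Y-\beta)\rangle\ge\delta H.$$
\end{definition}

If $\alpha,\alpha'$ have height at most $\epsilon H$ and are distinct from each other and from $X$, then
\begin{equation}\label{eq:disjoint}
\min\big(\zer(X-\alpha),\zer(X-\alpha')\big)\le\zer(\alpha-\alpha')+\Err(\epsilon H)=\Err(\epsilon H).
\end{equation}

\section{Curves, grids and labels}\label{section:lemmas}

We prove three lemmas. The `curve lemma' and the `grid lemma' show that close points satisfy algebraic equations. The `labels lemma' supplies labels that violate these equations. The grid lemma is needed only for Theorem \ref{theorem:g}.

The first is an auxiliary polynomial argument in the tradition of Bombieri and Pila \cite{BP}. See \cite{B} for a related bound on greatest common divisors.

\begin{lemma}[Curve lemma]
For each $\delta$ there are $d$ and $\epsilon$ such that, for all $K,H,X,Y$ as above, the points close to $(X,Y)$ are all zeros of one non-zero polynomial of degree at most $d$ in each variable.
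\end{lemma}

\begin{proof}
Put $d=\lceil3/\delta\rceil$. Implied constants here depend only on $\delta$, and $\Err$ means $\Err(\epsilon H)$. If there are fewer than $d^2$ close points, we interpolate. Otherwise take distinct close points $p_1,\dots,p_{d^2}$. By Cramer's rule there is a non-zero $Q$ of degree at most $d$ in each variable that vanishes at them, and whose non-zero coefficients are, up to sign, minors of the interpolation matrix. These coefficients have height $O(\epsilon H)$.

For a close point $p=(\alpha,\beta)$ write $\mu_p=\min(\zer(X-\alpha),\zer(Y-\beta))$. Expanding $Q$ about $p$ shows that, if $Q(X,Y)\ne Q(p)$, then
\begin{equation}\label{eq:taylor}
\mu_p\le\zer\big(Q(X,Y)-Q(p)\big)+\Err.
\end{equation}
By (\ref{eq:disjoint}) we have $\sum_j\mu_{p_j}\le\max_j\mu_{p_j}+\Err$. So if $Q(X,Y)\ne0$, then
$$3dH\le d^2\delta H\le h(Q(X,Y))+O(\epsilon H)\le2dH+O(\epsilon H).$$
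This is false for small $\epsilon$, and hence $Q(X,Y)=0$. If now $p$ is any close point with $Q(p)\ne0$, then (\ref{eq:taylor}) gives $\delta H\le h(Q(p))+O(\epsilon H)=O(\epsilon H)$. This is also false for small $\epsilon$.
\end{proof}

\begin{lemma}[Grid lemma]
For each $\delta$ there are $t$, $\epsilon$ and a non-zero integer polynomial $\Psi$ in $2t^2$ variables with the following property, for all $K$ and all $H\ge1/\epsilon$. If $X_1,\dots,X_t,Y_1,\dots,Y_t\in K$ have height at most $H$, and $p_{ij}$ is close to $(X_i,Y_j)$ for all $i,j$, then $\Psi$ vanishes at the array $(p_{ij})$.
\end{lemma}

\begin{proof}
Suppose not. We pass to a limit, as in the theory of globally valued fields \cite{BDHS}. List the non-zero integer polynomials in the entries of an infinite array. For each $\nu$ take a counterexample, with field $K_\nu$ and parameter $H_\nu$, in which $t\ge\nu$, $\epsilon=1/\nu$ and $\Psi$ is the product of the first $\nu$ polynomials. Let $F$ be a non-principal ultraproduct of the $K_\nu$. It contains elements $X_i,Y_j,\alpha_{ij},\beta_{ij}$ for all $i,j\ge1$, and all the $\alpha_{ij},\beta_{ij}$ together are algebraically independent over $\mathbb Q$.

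In this proof a function means a sequence $\phi=(\phi_\nu)$, and $\int\phi$ means the ultralimit of $H_\nu^{-1}\int\phi_\nu$. Write $\phi\preceq\psi$ if $\int\max(\phi-\psi,0)=0$. The elements $z$ with $\int\pol(z)=0$ form a subfield $F_0$, which contains the $\alpha_{ij}$ and $\beta_{ij}$. Non-zero coefficients from $F_0$, and the constants in the archimedean triangle inequality, have no effect on $\preceq$. Put
$$\mu_{ij}=\min\big(\zer(X_i-\alpha_{ij}),\zer(Y_j-\beta_{ij})\big).$$
Then $\int\mu_{ij}\ge\delta$. By (\ref{eq:disjoint}), the minimum of two of these functions from the same row or column is $\preceq0$.

\emph{Step 1: a relation among the $X_i$ and $Y_j$.} Choose integers $d,w$ with $2d/\delta<w\le d^2/8$, and take any $w$ rows and $w$ columns. Consider polynomials over $F_0$ in the corresponding $2w$ variables, of degree less than $d$ in each. Condition $(i,j)$ asks that the polynomial vanish identically when $\alpha_{ij}$ and $\beta_{ij}$ are substituted for the variables of row $i$ and column $j$. We claim that a non-zero polynomial satisfies all $w^2$ conditions. The argument is that of the quantum local lemma \cite{AKS}.

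For a set $\Gamma$ of conditions, let $\kappa(\Gamma)$ be the dimension of its solution space divided by $d^{2w}$. Let $\Gamma'$ be $\Gamma$ with row $i$ and column $j$ deleted. The substitution for $(i,j)$ sends solutions of $\Gamma$ to solutions of $\Gamma'$ in the other $2w-2$ variables, so
$$\kappa\big(\Gamma\cup\{(i,j)\}\big)\ge\kappa(\Gamma)-d^{-2}\kappa(\Gamma').$$
By induction on $|\Gamma|$, adding a condition multiplies $\kappa$ by at least $1-1/(4w)$. Indeed, the inductive hypothesis gives $\kappa(\Gamma)\ge(1-1/(4w))^{2w}\kappa(\Gamma')\ge\kappa(\Gamma')/2$, and $2d^{-2}\le1/(4w)$. This proves the claim.

Let $z$ be the value of such a polynomial at the chosen $X_i,Y_j$, and suppose that $z\ne0$. Given a matching of rows to columns, expand the polynomial in the differences $X_i-\alpha_{ij}$, $Y_j-\beta_{ij}$ for matched pairs and in the unmatched variables. Every monomial contains at least one difference from each matched pair. Hence
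$$\sum_{(i,j)\text{ matched}}\mu_{ij}\preceq d\sum_i\pol(X_i)+d\sum_j\pol(Y_j)-\log|z|.$$
At each place, choose a matching greedily in decreasing order of $\mu_{ij}$. Each omitted value is the minimum of two values in a common row or column. So the same bound holds for the sum over all $w^2$ pairs. Integrating gives $\delta w^2\le2wd$, a contradiction. Thus $z=0$.

\emph{Step 2: equations of bounded degree for the $X_i$.} Call a finite subfamily of the $X_i,Y_j$ \emph{free} if no non-zero polynomial over $F_0$ of degree less than $d$ in each variable vanishes on it. Choose a maximal free family with at most $w$ members of each kind. By Step 1 it has fewer than $w$ members of one kind, and by symmetry we may suppose that these are the $X_i$. Discard their rows. By maximality, each remaining $X_i$ is a root of a non-zero polynomial of degree less than $d$. Its coefficients lie in a fixed finite-dimensional $F_0$-subspace of the field $F_1$ generated by the family over $F_0$.

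Choose a transcendence basis $T_1,\dots,T_r$ for $F_1/F_0$ from the family, and put $T=(1,T_1,\dots,T_r)$. Take norms from $F_1$ to $F_0(T)$, clear a fixed denominator, homogenise, and pass to a factor. We get irreducible polynomials $R_i$ over $F_0$, of degree bounded independently of $i$ and homogeneous in their first $r+1$ variables, with $R_i(T,X_i)=0$. Each $R_i$ involves its last variable, because no non-zero form vanishes at $T$.

Let $\tau=\max(0,\pol(T_1),\dots,\pol(T_r))$. For a non-zero form $P$ over $F_0$ put
$$\lambda(P)=(\deg P)\tau-\log|P(T)|.$$
Then $0\preceq\lambda(P)$ and $\int\lambda(P)\le r\deg P$. The form $P_{ij}=R_i(\,\cdot\,,\alpha_{ij})$ is non-zero, since $R_i$ is irreducible and $X_i\ne\alpha_{ij}$. Expanding $R_i(T,X_i)=0$ in powers of $X_i-\alpha_{ij}$ gives $\mu_{ij}\preceq\lambda(P_{ij})$. In particular $r\ge1$.

\emph{Step 3: equations of bounded degree for the $Y_j$.} Fix $j$ and a large integer $e$. Consider polynomials $\Phi$ that are homogeneous of degree $e$ in $r+1$ variables and have degree at most $e$ in one more. They form a space of dimension $\gg e^{r+1}$. Requiring $P_{ij}$ to divide $\Phi(\,\cdot\,,\beta_{ij})$ imposes $O(e^{r-1})$ linear conditions. So some non-zero $\Phi$ meets this requirement for $N\gg e^2$ values of $i$. If $\Phi(T,Y_j)\ne0$, then for each of these $i$,
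$$\mu_{ij}\preceq e\tau+e\pol(Y_j)-\log|\Phi(T,Y_j)|.$$
These $\mu_{ij}$ lie in one column, so the same bound holds for their sum. Hence $N\delta\le e(r+1)$, which fails for a sufficiently large $e$ independent of $j$. Therefore $\Phi(T,Y_j)=0$.

Passing to a factor gives an irreducible relation $R'_j(T,Y_j)=0$ of bounded degree. As before, the forms $P'_{ij}=R'_j(\,\cdot\,,\beta_{ij})$ are non-zero and satisfy $\mu_{ij}\preceq\lambda(P'_{ij})$.

\emph{Step 4: counting parameters.} In each column, $P_{ij}$ and $P'_{ij}$ are coprime for only $O(1)$ values of $i$. To see this, note that the ideal generated by two coprime forms of bounded degree has codimension $O(e^{r-2})$ among the forms of large degree $e$. (The codimension is zero when $r=1$.) So for some $N\gg e^2$, any $N$ such ideals contain a common non-zero form $\Phi$ of degree $e$. For the corresponding indices,
$$\mu_{ij}\preceq\min\big(\lambda(P_{ij}),\lambda(P'_{ij})\big)\preceq\lambda(\Phi).$$
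Summing within the column gives $N\delta\le re$, which fails for large $e$.

On the other hand, $R_i$ and $R'_j$, written with different last variables, are non-proportional irreducible polynomials. By Gauss's lemma, $P_{ij}$ and $P'_{ij}$ are therefore coprime whenever $\alpha_{ij},\beta_{ij}$ are algebraically independent over the field generated by the coefficients of $R_i$ and $R'_j$.

An $s\times s$ block involves only $O(s)$ such coefficients, and has only $O(s)$ coprime positions. So its $2s^2$ entries $\alpha_{ij},\beta_{ij}$ have transcendence degree at most $s^2+O(s)$ over $\mathbb Q$. For large $s$ this contradicts their independence.
\end{proof}

Put $u=4k+1$ and let $L\ge u$. A \textbf{pattern} consists of distinct indices $l_1,\dots,l_u\le L$, distinct indices $l'_1,\dots,l'_u\le L$, and numbers $\omega_r,\omega'_r\in\{\pm\sqrt{-1}\}$ for $1\le r\le u$. It assigns to a pair $(x,y)$ of points of $\mathbb C^k$ the $u$ points
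\begin{equation}\label{eq:pattern}
\big(\theta_{l_r}(x)+\omega_r,\ \theta_{l'_r}(y)+\omega'_r\big)\in\mathbb C^2,\qquad1\le r\le u.
\end{equation}
A family of $N$ pairs is \textbf{disjoint} if its $2N$ points are all distinct.

\begin{lemma}[Labels lemma]
Suppose we are given finitely many pairs $(N,\Sigma)$, where $\Sigma\subseteq(\mathbb C^2)^{uN}$ is Zariski closed of codimension greater than $2kN$. Then there are labels $\theta_1,\dots,\theta_L\in\mathbb Z[x_1,\dots,x_k]$ such that, for each $(N,\Sigma)$, no pattern assigns an element of $\Sigma$ to a disjoint family of $N$ pairs.
\end{lemma}

\begin{proof}
Let $V$ be the space of $L$-tuples of complex polynomials of degree at most twice the largest $N$. Fix $(N,\Sigma)$ and a pattern. For a fixed disjoint family, (\ref{eq:pattern}) defines an affine map $V\to(\mathbb C^2)^{uN}$. No label is evaluated twice at the same point, so this map is surjective by interpolation. The preimage of $\Sigma$ therefore has codimension greater than $2kN$.

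Disjoint families form a variety of dimension $2kN$. Hence the union of all these preimages lies in a proper closed subset of $V$. There are finitely many choices of $(N,\Sigma)$ and pattern, and the integer points are Zariski dense in $V$.
\end{proof}

\section{Counting links and captures}\label{section:counting}

We now fix the functions $f$ and $g$, and count the two kinds of overlap that can cause a collision. We will use the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST}: a bipartite graph with $n$ vertices on each side and no $K_{t,t}$ has $O_t(n^{2-1/t})$ edges.

\subsection{Choice of parameters}\label{section:parameters}

Set
$$m=k+1,\quad\gamma=\frac1{1600m},\quad\sigma=\frac{\gamma^3}{2m^2},\quad L=\left\lceil\frac{8u}{\sigma}\right\rceil,\quad\delta=\frac{\sigma^2}{8L}.$$
Take $d,t,\Psi$ from the curve and grid lemmas, and let $\epsilon$ be the smaller of the two values they provide. We apply the labels lemma to two sets.

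\begin{enumerate}
\item Let $N_1=(d+1)^2$. Let $\Sigma_1$ consist of the $uN_1$-tuples of points that are all zeros of one non-zero polynomial of degree at most $d$ in each variable. This set is closed, of codimension at least $uN_1-(N_1-1)>2kN_1$.

\item Let $\Sigma$ consist of the $s\times s$ arrays of points of $\mathbb C^2$ whose $t\times t$ subarrays are all zeros of $\Psi$. On any component of $\Sigma$, choose a transcendence basis from the coordinate functions. The positions contributing both coordinates to the basis contain no $t\times t$ subarray. Fix $s\ge2$ so large that this limits their number to $s^2/2$. Then $\dim\Sigma\le3s^2/2$. With $N_2=s^2$, the set $\Sigma_2=\Sigma^u$ has codimension at least $uN_2/2>2kN_2$.
\end{enumerate}

This fixes the labels. From now on, implied constants may depend on these choices but \emph{not on $M$}. We take $M$ sufficiently large in terms of them, and write $D=2LM$.

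Let $A$ be a set of $n\ge1$ elements of a number field $K\subseteq\mathbb C$ containing $\sqrt{-1}$. Put
$$A_0=A\cup\{2\},\qquad U=\{x\in A^k:g(x)\ne0\}.$$
For $x\in U$ let $\eta(x)=\max_{0\le i\le k}h(x_i)$. The convention $x_0=2$ ensures that $\eta(x)\ge\log2$. For $a\in A_0$ and $0\le i\le k$ define
$$W(a)=D\pol(a),\qquad Z_i(x)=\sum_{l=1}^L\sum_{\omega=\pm\sqrt{-1}}\zer\big(x_i^M-\theta_l(x)-\omega\big),$$
and let $Z(x)=\sum_iZ_i(x)$. By (\ref{eq:shift}), each term of $Z_i(x)$ has integral $Mh(x_i)+O(\eta(x))$. Applying (\ref{eq:shift}) to all the factors $x_i^M-\theta_l(x)-\omega$ of $g(x)$ gives
\begin{gather}
\int Z_i(x)=Dh(x_i)+O(\eta(x)),\label{eq:mass}\\
\Big|\log|g(x)|-\sum_{i=0}^kW(x_i)+Z(x)\Big|\le\Err(\eta(x)),\label{eq:local}\\
h(g(x))\le mD\eta(x)+O(\eta(x)).\label{eq:height}
\end{gather}

\subsection{Links}

\begin{definition}
A pair $(x,y)$ of distinct points of $U$ is \textbf{linked} over $(b,b')\in A_0^2$ if there are $0\le i,j\le k$ with $x_i=b$, $y_j=b'$ and
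$$\langle Z_i(x),Z_j(y)\rangle\ge\sigma D\max(\eta(x),\eta(y)).$$
\end{definition}

\begin{lemma}\label{lemma:links}
\leavevmode
\begin{enumerate}
\item A disjoint family of pairs linked over one $(b,b')$ has $O(1)$ members.
\item Any disjoint family of linked pairs has $O(n^{2-1/s})$ members.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a linked pair, with notation as in the definition, and put $\eta=\max(\eta(x),\eta(y))$. By (\ref{eq:mass}),
\begin{equation}\label{eq:comparable}
\sigma\eta/2\le h(b),h(b')\le\eta.
\end{equation}
Form a bipartite graph on two copies of $\{1,\dots,L\}$. Join $l$ to $l'$ if, for some $\omega,\omega'$, the corresponding terms of $Z_i(x)$ and $Z_j(y)$ have overlap at least $\sigma M\eta/(4L)$.

This graph has a matching of size $u$. Otherwise fewer than $2u$ vertices would meet all its edges. The two terms belonging to any vertex have total integral at most $4M\eta$, so subadditivity would give
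$$\langle Z_i(x),Z_j(y)\rangle<8uM\eta+4L^2\cdot\frac{\sigma M\eta}{4L}\le\sigma D\eta,$$
which is a contradiction.

Such a matching specifies a pattern, which we attach to $(x,y)$. The coordinates of the points (\ref{eq:pattern}) have height $O(\eta)$. Since $M$ is large, (\ref{eq:comparable}) shows that these $u$ points are close to $(b^M,b'^M)$ for any parameter $H$ with
\begin{equation}\label{eq:range}
M\max(h(b),h(b'))\le H\le2M\eta/\sigma.
\end{equation}
There are $O(1)$ patterns, so in both parts we may assume that all the pairs have the same pattern.

For part 1, take $H=M\max(h(b),h(b'))$, which is the same for every pair. By the curve lemma, any $N_1$ of the pairs would be assigned an element of $\Sigma_1$. Our choice of labels forbids this.

For part 2, choose for each pair one $(b,b')$ over which it is linked. These form the edges of a bipartite graph on two copies of $A_0$, and by part 1 each edge comes from $O(1)$ pairs. It suffices to show that this graph contains no $K_{s,s}$.

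Suppose it contains one, and select one pair for each of its edges. Let $b_*$ be a vertex of greatest height in it, and take $H=Mh(b_*)$. Every edge has an endpoint adjacent to $b_*$, and by (\ref{eq:comparable}) that endpoint has height at least $\sigma h(b_*)/2$. So (\ref{eq:range}) holds for all the selected pairs. Now apply the grid lemma to every $t\times t$ subarray, for each of the $u$ points of the pattern. It shows that these $N_2$ pairs are assigned an element of $\Sigma_2$, which is again forbidden.
\end{proof}

\subsection{Captures}

\begin{definition}
A point $x\in U$ is \textbf{captured} by $a\in A_0$ if
$$\langle Z(x),W(a)\rangle\ge\gamma D\max(h(a),\eta(x)).$$
\end{definition}

Since $\int W(a)=Dh(a)$, this forces $h(a)\ge\gamma\eta(x)>0$.

\begin{lemma}\label{lemma:captures}
Only $O(n^{3/2})$ points of $U$ are captured by some element of $A_0$.
\end{lemma}

\begin{proof}
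Put $\rho=\gamma/m$. Assign each captured point $x$ to one element $a$ that captures it, and let $C_a$ be the set of points assigned to $a$. By subadditivity we can choose $i(x)$ with
$$\langle Z_{i(x)}(x),W(a)\rangle\ge\rho Dh(a).$$
Write $b(x)=x_{i(x)}$.

Fix $a$ with $C_a$ non-empty. On the places where $W(a)>0$, the formula $\mathbb E\phi=\int\phi W(a)/(Dh(a))$ defines a probability measure. For $x\in C_a$, the function
$$\phi_x=\frac{\min(Z_{i(x)}(x),W(a))}{W(a)}$$
takes values in $[0,1]$ and has mean at least $\rho$. Call $(x,y)\in C_a^2$ \emph{good} if $\mathbb E\phi_x\phi_y\ge\rho^2/2$. For any $B\subseteq C_a$, Cauchy--Schwarz gives $\sum_{x,y\in B}\mathbb E\phi_x\phi_y\ge\rho^2|B|^2$. Hence $B^2$ contains at least $\rho^2|B|^2/2$ good pairs.

Since $\min(\phi_x,\phi_y)\ge\phi_x\phi_y$, a good pair satisfies
$$\langle Z_{i(x)}(x),Z_{i(y)}(y)\rangle\ge\frac{\rho^2}{2}Dh(a)\ge\sigma D\max(\eta(x),\eta(y)).$$
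So if $x\ne y$, it is linked over $(b(x),b(y))$.

First take $B=\{x\in C_a:b(x)=b\}$. By part 1 of Lemma \ref{lemma:links}, a maximal disjoint family of good pairs in $B$ uses $O(1)$ points. Every good pair of distinct points of $B$ contains one of them. So $B^2$ has $O(|B|)$ good pairs, and therefore $|B|=O(1)$.

Next fix $(b,b')$, and consider the good pairs with $x\ne y$ and $(b(x),b(y))=(b,b')$. The sets $C_a$ are disjoint, so by the same lemma such pairs occur for only $O(1)$ values of $a$. By the previous paragraph each $a$ supplies $O(1)$ of them. There are thus $O(n^2)$ good pairs of distinct points in total. The previous paragraph also gives $\sum_a|C_a|\ll n^2$, which bounds the diagonal pairs. Hence $\sum_a|C_a|^2\ll n^2$, and Cauchy--Schwarz yields $\sum_a|C_a|\ll n^{3/2}$.
\end{proof}

\section{Proving Theorems \ref{theorem:f} and \ref{theorem:g}}\label{section:proofs}

We prove the injectivity statements for any finite $A\subseteq\mathbb C$, with $A^k$ replaced by $U=\{x\in A^k:g(x)\ne0\}$. For real $A$ we have $U=A^k$.

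Consider the $\mathbb Q$-algebra generated by $A$, the inverses of the non-zero elements of $A-A$, and the numbers $1/g(x)$ for $x\in U$. By the Nullstellensatz, its quotient by a maximal ideal is a number field. The quotient map is injective on $A$, keeps $g$ non-zero on $U$, and preserves every collision of $f$ or $g$ on $U$. We may therefore assume that $A$ lies in a number field, and use the notation of Section \ref{section:counting}.

\subsection{Proof of Theorem \ref{theorem:f}}

By Lemma \ref{lemma:captures} it suffices to show that $f$ is injective on the uncaptured points of $U$. Suppose that $x\ne y$ are uncaptured and that $f(x)=f(y)$. Writing $G=g(x)$ and $G'=g(y)$, we have
\begin{equation}\label{eq:collision}
G-G'=\sum_{j=1}^k\frac{y_j}{G'^{\,24m+j}}-\sum_{j=1}^k\frac{x_j}{G^{24m+j}}.
\end{equation}
By symmetry assume that $\eta=\eta(x)\ge\eta(y)$. Choose $i$ with $h(x_i)=\eta$ and put $W=W(x_i)$, so that $\int W=D\eta$. Neither point is captured by $x_i$, so
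$$\langle Z(x),W\rangle,\ \langle Z(y),W\rangle<\gamma D\eta.$$

Fix one function $E=\Err(\eta)$ that bounds the errors in (\ref{eq:local}) for $x$ and $y$, bounds every $\pol(x_j)$ and $\pol(y_j)$, and is at least $\log(2k)$ at the archimedean places. Put $\xi=8\gamma=1/(200m)$. Let $\Omega$ be the set of places where $W>0$ and each of $Z(x),Z(y),E$ is at most $\xi W$. Outside $\Omega$ we have
$$\xi W\le\min(Z(x),W)+\min(Z(y),W)+E.$$
So the integral of $W$ outside $\Omega$ is at most $D\eta/4+O(\eta)$, and
\begin{equation}\label{eq:omega}
\int_\Omega W\ge D\eta/2.
\end{equation}

Now work at a place in $\Omega$. Here the logarithmic absolute value of a sum of at most $2k$ terms exceeds that of its largest term by at most $\xi W$. By (\ref{eq:local}),
$$\log|G|\ge(1-2\xi)W,\qquad\log|G'|\ge-2\xi W.$$
Substituting into (\ref{eq:collision}) gives
$$\log|G-G'|\le2\xi W+2\xi(24m+k)W=W/4.$$
But $G=G'+(G-G')$, so one of $\log|G'|$ and $\log|G-G'|$ is at least $(1-3\xi)W\ge W/2$. It must be the first. Using (\ref{eq:collision}) again with this improved bound, we obtain
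$$\log|G-G'|\le2\xi W-12mW\le-6mW.$$

If $G\ne G'$, then (\ref{eq:omega}), the product formula and (\ref{eq:height}) give
$$3mD\eta\le\int\zer(G-G')=h(G-G')\le2mD\eta+O(\eta).$$
This is false for large $M$, so $G=G'$.

Let $j$ be the least index with $x_j\ne y_j$. Equation (\ref{eq:collision}) becomes
$$x_j-y_j=\sum_{j<r\le k}(y_r-x_r)G^{j-r}.$$
In particular $j<k$, and on $\Omega$ we have $\log|x_j-y_j|\le2\xi W-W/2\le-W/4$. Hence
$$D\eta/8\le h(x_j-y_j)=O(\eta).$$
This too is false for large $M$. \qed

\subsection{Proof of Theorem \ref{theorem:g}}

Remove from $U$ the captured points, and also the points of a maximal disjoint family of linked pairs. By Lemmas \ref{lemma:links} and \ref{lemma:captures}, this removes $O(n^{2-1/s})$ points. By maximality, no two remaining points are linked.

Suppose that two distinct remaining points satisfy $g(x)=g(y)$. Assume that $\eta=\eta(x)\ge\eta(y)$, and choose $i$ with $h(x_i)=\eta$. Comparing (\ref{eq:local}) for $x$ and for $y$ gives
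$$Z_i(x)\le Z(x)\le\sum_{j=0}^kW(x_j)+\sum_{j=0}^kZ_j(y)+\Err(\eta).$$
Take overlaps with $Z_i(x)$. Since $x$ is uncaptured and $(x,y)$ is not linked, subadditivity yields
\begin{align*}
\int Z_i(x)&\le\sum_{j=0}^k\langle Z(x),W(x_j)\rangle+\sum_{j=0}^k\langle Z_i(x),Z_j(y)\rangle+O(\eta)\\
&\le m(\gamma+\sigma)D\eta+O(\eta).
\end{align*}
By (\ref{eq:mass}) the left side is $D\eta+O(\eta)$. Since $m(\gamma+\sigma)<1/2$, this is impossible for large $M$. The theorem follows with $c=1/s$. \qed

\begin{thebibliography}{99}

\bibitem{AKS} A. Ambainis, J. Kempe and O. Sattath. A quantum Lov\'asz local lemma. \emph{J. ACM} 59, 2012.

\bibitem{BRZ} A. Balog, O. Roche-Newton and D. Zhelezov. Expanders with superquadratic growth. \emph{Electron. J. Combin.} 24, 2017.

\bibitem{B} B. Barrios. An upper bound for the generalized greatest common divisor of rational points. arXiv:2411.06050.

\bibitem{BDHS} I. Ben Yaacov, P. Destic, E. Hrushovski and M. Szachniewicz. Globally valued fields: foundations. Preprint, 2024.

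\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov. The sum-product conjecture is false for real numbers. arXiv:2605.28781.

\bibitem{BG} E. Bombieri and W. Gubler. \emph{Heights in Diophantine Geometry}. Cambridge University Press, 2006.

\bibitem{BP} E. Bombieri and J. Pila. The number of integral points on arcs and ovals. \emph{Duke Math. J.} 59, 1989.

\bibitem{ER} G. Elekes and L. R\'onyai. A combinatorial problem on polynomials and rational functions. \emph{J. Combin. Theory Ser. A} 89, 2000.

\bibitem{GK} M. Z. Garaev and S. V. Konyagin. On polynomial expanders with many variables. arXiv:2608.26349.

\bibitem{J} T. G. F. Jones. New results for the growth of sets of real numbers. arXiv:1202.4972.

\bibitem{KST} T. K\H{o}v\'ari, V. T. S\'os and P. Tur\'an. On a problem of K. Zarankiewicz. \emph{Colloq. Math.} 3, 1954.

\bibitem{O} OpenAI. The weak pinned planar distance theorem. Preprint, github.com/openai/math, 2026.

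\bibitem{P} C. Pohoata. Split primes and the Elekes--R\'onyai problem. arXiv:2606.13619.

\bibitem{Po} B. Poonen. Multivariable polynomial injections on rational numbers. arXiv:0902.3961.

\bibitem{RSS} O. E. Raz, M. Sharir and J. Solymosi. Polynomials vanishing on grids: the Elekes--R\'onyai problem revisited. \emph{Amer. J. Math.} 138, 2016.

\bibitem{R} M. Rudnev. On distinct cross-ratios and related growth problems. arXiv:1705.01830.

\bibitem{S} J. H. Silverman. Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups. arXiv:math/0407415.

\bibitem{SZ} J. Solymosi and J. Zahl. Improved Elekes--Szab\'o type estimates using proximity. \emph{J. Combin. Theory Ser. A} 201, 2024.

\end{thebibliography}

\end{document}
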